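\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Word}{\textnormal{\textsc{Word}}}
\newcommand{\Decompose}{\textnormal{\textsc{Decompose}}}
\newcommand{\Scov}{\Sigma_{\mathrm{cov}}}
\newcommand{\Sin}{\Sigma_{\mathrm{in}}}
\newcommand{\Sout}{\Sigma_{\mathrm{out}}}
\newcommand{\Sctr}{\Sigma_{\mathrm{ctr}}}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}
\title{Optimal DAG Projections from Padded Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

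\begin{document}
\maketitle
\begin{abstract}
We give a deterministic almost-linear-time algorithm that turns a directed graph with polynomially bounded positive integer weights into an acyclic graph with
\[
 2^{\OO((\log\log n)^2)}
\]
copies of each vertex and edge, preserving all distances within a factor of $1+1/\polylog n$. This improves and derandomizes the $n^{o(1)}$ bound of Haeupler, Jiang, and Saranurak. We prove a matching lower bound that holds even for stretch $\log^{0.99}n$. In particular, such DAG projections cannot always have near-linear size.
\end{abstract}

\section{Introduction}

Many distance problems are easier on directed acyclic graphs (DAGs) than on general directed graphs, and recent work seeks general reductions to the acyclic case. Assadi, Hoppenworth, and Wein~\cite{AHW25} covered the distances of a directed graph by few DAGs with polylogarithmic distortion. Filtser~\cite{Fil26} lowered the distortion to $\tilde\OO(\log n)$. Haeupler, Jiang, and Saranurak~\cite{HJS26b} reached $1+\eps$ by allowing several copies of each vertex. A \emph{DAG projection} of $G$ is a weighted DAG whose vertices are copies of vertices of $G$ and whose edges are copies of the corresponding edges of $G$, with the same weights. Its \emph{width} is the largest number of copies of one vertex. It has \emph{stretch} $\alpha$ if, whenever $u$ reaches $v$ in $G$, some copy of $u$ has distance at most $\alpha\dist_G(u,v)$ to some copy of $v$.

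For polynomially bounded weights and $\eps\ge1/\polylog n$, the randomized algorithm of~\cite{HJS26b} builds a projection with stretch $1+\eps$, width $n^{o(1)}$, and $m^{1+o(1)}$ edges in $m^{1+o(1)}$ time. It has been used to transfer results on hopsets and distance preservers from DAGs to all directed graphs~\cite{HJS26b,BDH+26}. Each such transfer inherits the overhead and the randomness of the construction. This leaves open how small the overhead can be, in particular whether it can be polylogarithmic, and whether a fast deterministic construction exists. We determine the overhead up to the constant in the exponent and attain it deterministically.

Logarithms are base two, and running times refer to a word RAM with $\OO(\log(nW))$-bit words.

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with $n$ vertices, $m$ edges, and integer weights in $[1,W]$, and let $0<\eps\le1$. For some
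\[
 \omega=\bigl(\log(nW)/\eps\bigr)^{\OO(\log\log n)},
\]
a deterministic algorithm constructs a DAG projection of $G$ with stretch $1+\eps$, width at most $\omega$, and at most $\omega m$ edges in time $(m+n)\,\omega\, n^{\OO(1/\log\log n)}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Fix $0<\xi<1$. For all sufficiently large $n$, there is a directed graph with $n$ vertices, at most $2n$ edges, and integer weights in $[1,n^2]$ for which every DAG projection with stretch at most $(\log n)^{1-\xi}$ has
\[
 n\,(\log n)^{\Omega(\xi^2\log\log n)}
\]
vertices and edges.
\end{theorem}

Thus, for polynomially bounded weights and every stretch between $1+1/\polylog n$ and $(\log n)^{1-\xi}$, the worst-case overhead in both width and size is $2^{\Theta((\log\log n)^2)}$.

\subsection{Techniques}

We build on the size-sensitive padded decomposition of Duong~\cite{Duo26}, designed for negative-weight shortest paths. It covers a graph by an ordered list of overlapping pieces so that short walks rarely move against the order. Its guiding idea is that much smaller pieces can pay for a larger overhead. Accordingly, it drives the pieces below a size cutoff in one round, and a large set that resists splitting has small diameter and supplies a center. There are few centers because each accounts for many vertices. In~\cite{Duo26}, the cost of handling centers limits the size reduction in this step to a factor of $\OO(\sqrt{\log n})$. We use the same tradeoff with polynomial size reductions, so that a polylogarithmic overhead is paid only $\OO(\log\log n)$ times.

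As in~\cite{HJS26b}, we recurse on the small pieces and route through centers when a path meets a large one. The obstacle is again the cost of the centers: a shortest-path tree for each center would copy every vertex polynomially many times. Instead, we compress the shortest paths between $c$ centers into a graph on $\OO(c^6)$ vertices, whose edges stand for paths that use each other vertex at most twice. We then recurse on this graph as well. Two further changes adapt the decomposition to our setting. The mass of a vertex doubles whenever it is duplicated, which bounds the overlap at every vertex rather than on average. A single cover also serves all distance scales.

The lower bound has $\Theta(\log\log n)$ levels. Each level places a copy of the previous graph at every vertex of an expanding Cayley graph. A route follows a random walk of $h=(\log n)^{\Omega(1)}$ steps, which multiplies the required number of copies by $\Omega(h)$. The absence of short relations in the group forces every approximate path to take the same steps. Convexity then forces it to use the same terminals in each copy. Keeping these two tasks separate lets each level increase the size only polynomially.

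\subsection{Related work}

\paragraph{Padded decompositions.} Overlapping ball growing goes back to the sparse covers of Awerbuch and Peleg~\cite{AP90}. Chechik, Liu, Rotem, and Sidford~\cite{CLRS20} used it for directed girth. Haeupler, Jiang, and Saranurak~\cite{HJS26a} and Li~\cite{Li26} used it to replace the randomized directed low-diameter decompositions of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNWN25}, and projections were introduced for this purpose in~\cite{HJS26a}. The size-dependent tradeoff in~\cite{Duo26} descends from Seymour~\cite{Sey95} and from Li, Mowry, and Rao~\cite{LMR26}. Our padded splits, their composition lemma, and the three-way heavy split are those of~\cite{Duo26}; we include their short proofs.

\paragraph{Spanners and preservers.} Hierarchies with $\OO(\log\log n)$ levels are familiar from near-additive spanners and emulators of undirected graphs~\cite{EP04,TZ06}. Our center graph uses the observation behind Bodwin's bound for directed distance preservers~\cite{Bod21}: among three paths through two given vertices, two visit them in the same order. Our lower bound follows the recursive substitution scheme of Abboud, Bodwin, and Pettie~\cite{ABP18}. Its use of convexity comes from~\cite{Beh46,Hes03,CE06}.

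\paragraph{DAG covers.} The covers of~\cite{AHW25,Fil26} do not copy vertices within a DAG, but they may add shortcut edges that are absent from $G$. Theorem~\ref{thm:lower} concerns projections and makes no claim about that model.

\subsection{Organization}
Section~\ref{sec:prelim} restates projections in terms of words. Section~\ref{sec:center} constructs the center graph, Section~\ref{sec:decomp} gives the decomposition, and Section~\ref{sec:upper} combines them to prove Theorem~\ref{thm:main}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and depends only on Section~\ref{sec:words}.

\section{Framework and preliminaries}\label{sec:prelim}

\subsection{Overview}

A topological order of a projection is a sequence of vertices of $G$ with repetitions. We construct this sequence directly. Given a graph, we compute an ordered cover by small pieces and a short list of centers. We recursively obtain sequences for the pieces and for the center graph. A shortest path is then approximated in three parts. Its beginning and end avoid the vicinity of the centers and fit into a few repetitions of the sequences for the pieces. Its middle is replaced by a walk between two centers.

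\subsection{Graphs and words}\label{sec:words}

We delete loops and keep only the lightest of any parallel edges, so a walk is determined by its vertex sequence. Write $w(P)$ for the weight of a walk $P$. A single vertex is a walk of weight zero. For a graph $F$, let $F[S]$ be the subgraph induced by $S$, and let $\dist_F$ denote directed distance.

A \emph{word} is a finite sequence of vertices. Its \emph{width} is the largest number of occurrences of one vertex. It \emph{contains} a walk if the vertex sequence of the walk is a subsequence, not necessarily contiguous. A word has \emph{stretch $\alpha$ for $F$} if, for all $u,v$ with $\dist_F(u,v)<\infty$, it contains a $u$-to-$v$ walk of weight at most $\alpha\dist_F(u,v)$. The case $u=v$ is included. We write $\Sigma^q$ for $q$ repetitions of $\Sigma$.

\begin{lemma}[Words and projections]\label{lem:words}
A word with width $\omega$ and stretch $\alpha$ for $G$ can be converted in $\OO(\omega(m+n))$ time into a DAG projection with width $\omega$, stretch $\alpha$, and at most $\omega m$ edges. Conversely, a topological order of a DAG projection gives a word that contains the image of each of its paths.
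\end{lemma}
\begin{proof}
Make one copy for each position in the word. For every edge $(u,v)$ and every occurrence of $u$, add an edge to the next occurrence of $v$, if there is one. A right-to-left scan finds these edges. Any walk contained in the word lifts to a path: start at the first occurrence of its first vertex and always move to the earliest available occurrence. The converse is immediate.
\end{proof}

\subsection{Parameters}

Assume $n\ge16$. Let $L$ be an integer of order $\log(nW)$ with a sufficiently large constant factor, so that in particular $2^L\ge12n^2$. Put $d_0=2^{L-1}$. A graph is \emph{admissible} if it has at most $n$ vertices and positive integer weights of total at most $d_0$. All recursive instances will be admissible.

In Sections~\ref{sec:center}--\ref{sec:upper}, $F$ is an admissible graph with $N$ vertices. Let $\vol(v)$ be one plus the number of edges of $F$ incident to $v$, and let $M=\vol(V(F))$. Since $M\le3n^2$, we have
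\begin{equation}\label{eq:volume}
 4M\le2^L.
\end{equation}

\section{Center graph}\label{sec:center}

We first show that connecting a few vertices to each other is an instance of the original problem on a small graph.

\begin{theorem}[Center graph]\label{thm:center}
Let $C\subseteq V(F)$ have size $c\ge1$. In $M(cL)^{\OO(1)}$ time, one can deterministically construct a graph $H$ such that
\begin{enumerate}[label=(\roman*)]
\item $C\subseteq V(H)\subseteq V(F)$ and $|V(H)|\le2c^6$;
\item $H$ has at most twice as many edges as $F$, and at most twice its total weight;
\item a word with width $\omega$ and stretch $\alpha$ for $H$ expands, in $\OO(\omega M)$ time, to a word of width at most $2\omega$ that contains an $x$-to-$y$ walk in $F$ of weight at most $\alpha\dist_F(x,y)$ for all $x,y\in C$ at finite distance.
\end{enumerate}
\end{theorem}

\subsection{Canonical paths}

Number the edges $e_1,e_2,\ldots$. Among the shortest paths between two vertices, call the one minimizing $\sum_{e_i\in P}2^{-i}$ \emph{canonical}. It is unique and simple, and its subpaths are canonical. Hence two canonical paths that visit $u$ before $v$ agree between $u$ and $v$.

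This lexicographic rule is standard; see~\cite{HM94}. The tree of canonical paths from a source can be found in $\OO(M\log n)$ time. Run Dijkstra's algorithm, then attach the vertices in order of distance. Two candidate paths to a new vertex agree up to a lowest common ancestor and are edge-disjoint afterward. The path containing the lowest-numbered of these remaining edges loses. Ancestor pointers at power-of-two distances, stored with the smallest edge number they skip, decide each comparison in $\OO(\log n)$ time.

\subsection{Marking triples}

Let $\mathcal P$ be the set of canonical paths between ordered pairs of vertices of $C$, so $|\mathcal P|\le c^2$. Mark the vertices of $C$. For every three paths in $\mathcal P$ that have a common vertex, choose one such vertex $z$. For each of the three pairs among these paths, mark both ends of their maximal common subpath through $z$. This subpath may consist of $z$ alone. The number of marked vertices is at most
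\[
 c+6\binom{c^2}{3}\le2c^6.
\]
Cut every path of $\mathcal P$ at all its marked vertices, and call the resulting subpaths \emph{segments}. Equal subpaths count as one segment.

\begin{lemma}[Two segments]\label{lem:two}
Every unmarked vertex lies on at most two segments.
\end{lemma}
\begin{proof}
Suppose an unmarked vertex $v$ lies on three distinct segments. They come from three distinct paths, because each path is simple. Let $z$ be the vertex chosen for this triple. If $z\ne v$, two of the three paths visit $z$ and $v$ in the same order and therefore agree between them. If $z=v$, take any two of the paths. In both cases, $v$ lies on the maximal common subpath of these two paths through $z$. Both ends of this subpath are marked, so the two paths have the same segment through $v$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Let $V(H)$ be the set of marked vertices. For each segment, add an edge between its ends with the weight of the segment. Segments are canonical, so there are no parallel edges. Each triple is processed in $\OO(N)$ time, which gives the time bound and (i).

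An edge of $F$ with an unmarked end lies on at most two segments by Lemma~\ref{lem:two}. An edge with two marked ends can lie only on the segment consisting of that edge. This proves (ii).

For (iii), insert after each occurrence of a marked vertex $u$ the interiors of all segments starting at $u$, one after another. Marked vertices still occur at most $\omega$ times, and unmarked vertices occur at most $2\omega$ times. A walk in $H$ contained in the old word expands to a walk in $F$ of the same weight contained in the new word. Finally, $\dist_H(x,y)\le\dist_F(x,y)$ for $x,y\in C$, since the canonical path is a concatenation of segments.
\end{proof}

\section{Padded decomposition}\label{sec:decomp}

Let $\mathcal Y=(Y_1,\ldots,Y_k)$ be an ordered cover of $V(F)$. \emph{Cutting} a walk means dividing its vertex sequence into consecutive nonempty subwalks, so that each cut omits one edge. A walk is \emph{monotone} if it can be cut into subwalks that lie in members of strictly increasing index. It has \emph{at most $j$ descents} if it can be cut into at most $j+1$ monotone subwalks. Descents are the ascents of~\cite{Duo26} with the order reversed.

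A \emph{region} is a pair $(x,S)$ with \emph{center} $x\in S\subseteq V(F)$. Given a list of regions, a vertex $v$ is \emph{$\rho$-anchored} if some listed region $(x,S)$ has $v\in S$ and
\[
 \dist_{F[S]}(v,x)\le\rho,\qquad\dist_{F[S]}(x,v)\le\rho.
\]

\begin{theorem}[Padded decomposition]\label{thm:decomp}
For any cutoff $1\le Z<N$, a deterministic algorithm constructs an ordered cover of $V(F)$ and a list of regions in $ML^{\OO(1)}$ time, such that
\begin{enumerate}[label=(\roman*)]
\item every member has at most $Z$ vertices, and every vertex lies in at most $L$ members;
\item there are at most $2L^2N/Z$ regions, and every vertex lies in at most $2L^2$ of them;
\item for every $0<\rho\le d_0$, a walk $P$ with no $\rho$-anchored vertex has at most $48L^3w(P)/\rho$ descents.
\end{enumerate}
\end{theorem}

\subsection{Walk descents}

\begin{definition}[Padded split]
An ordered pair $(Y_1,Y_2)$ with union $S$ is a \emph{$\delta$-padded split} of $S$ if $\dist_{F[S]}(u,v)>\delta$ for all $u\in Y_2\setminus Y_1$ and $v\in Y_1\setminus Y_2$. Splitting a member of an ordered cover replaces it by the two parts, in this order and in its position.
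\end{definition}

Fix $x\in S$, a radius $r$, and $\delta>0$. An outward \emph{padded ball} has a \emph{core} $B^\circ$ and a \emph{pad} $B$, consisting of the vertices at distance at most $r$ and $r+\delta$ from $x$ in $F[S]$. Its \emph{shell} is $\partial B=B\setminus B^\circ$. Inward balls use distances to $x$. By the triangle inequality, an outward ball gives the $\delta$-padded split $(S\setminus B^\circ,B)$, and an inward ball gives $(B,S\setminus B^\circ)$.

\begin{lemma}[Composition]\label{lem:composition}
Suppose $\mathcal Y$ is obtained from $(V(F))$ by successive splits, and every split of a member that meets the walk $P$ is $\delta$-padded. Then $P$ has at most $w(P)/\delta$ descents.
\end{lemma}
\begin{proof}
Cut $P$ greedily into maximal subwalks of weight at most $\delta$. Each subwalk except the last has weight greater than $\delta$ together with the following edge, so there are at most $w(P)/\delta$ cuts. We show by induction on the splits that each of these subwalks is monotone.

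When $S$ is split into $(Y_1,Y_2)$, at most one part of the subwalk is assigned to $S$. If this part lies in $Y_1$, assign it there. Otherwise let $u$ be its first vertex outside $Y_1$. Every later vertex of the part is within distance $\delta$ of $u$ in $F[S]$, so none lies in $Y_1\setminus Y_2$. Assign the vertices before $u$ to $Y_1$ and the rest to $Y_2$.
\end{proof}

\subsection{Construction}

Every member of the current cover has a \emph{scale} $d$. Let $t(v)$ be the number of current members that contain $v$. Define
\begin{equation}\label{eq:mass}
 \mu(v)=\vol(v)\,2^{t(v)},\qquad \eta=\frac1{12L^2},\qquad \Lambda=\frac L\eta=12L^3.
\end{equation}
We call $\mu$ the \emph{mass}. It is updated after each step and never decreases. The charges below are used only in the analysis.

\begin{quote}\small
\textbf{Algorithm 1.} $\Decompose(F,Z)$.
\begin{enumerate}[label=\arabic*.]
\item Start with the cover $(V(F))$, of scale $d_0$. While some member $S$ has more than $Z$ vertices, let $d$ be its scale, put $\delta=d/(4\Lambda)$, pick $x\in S$, and perform steps 2--4.
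\item In each direction, search for the least $r\in\{0,\delta,\ldots,(\Lambda-1)\delta\}$ whose padded ball around $x$ in $F[S]$ satisfies $\mu(\partial B)\le\eta\mu(B^\circ)$. Run the two searches in lockstep, and stop both as soon as one returns a pad with at most $|S|/2$ vertices.
\item \emph{Light step.} If such a pad is returned, split $S$ by that ball. Both parts keep scale $d$. Charge the vertices of the core.
\item \emph{Heavy step.} Otherwise, in each direction, choose the padded ball whose shell has least mass among the radii $r\in\{\Lambda\delta,\ldots,(2\Lambda-1)\delta\}$. Denote the outward and inward balls by $(B_+^\circ,B_+)$ and $(B_-^\circ,B_-)$. Replace $S$ by
\[
 (S\setminus B_+^\circ,\ \ B_+\cap B_-,\ \ B_+\setminus B_-^\circ).
\]
The middle set receives scale $d/2$ and the other two keep $d$. Record the region $(x,S)$ and charge all vertices of $S$.
\end{enumerate}
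\end{quote}

A heavy step consists of two $\delta$-padded splits. The outward ball splits $S$. The inward ball, restricted to $B_+$, then splits $B_+$; restriction does not shorten distances. Both pads have radius at most $d/2$, so every vertex of the middle set is $(d/2)$-anchored. Since all other sets keep the scale of their parent, we obtain the invariant
\begin{equation}\label{eq:anchor}
 \text{every vertex of a member of scale $d<d_0$ is $d$-anchored.}
\end{equation}
If $d<1$, the middle set that first received this scale was $\{x\}$. Hence members of scale less than one are never split.

\subsection{Accounting for overlaps}

\begin{lemma}[Bounded overlap]\label{lem:overlap}
Throughout Algorithm 1, the searches in step 2 are well defined, $\mu(V(F))\le4M$, and $t(v)\le L$ for every $v$. Every vertex is charged at most $2L^2$ times.
\end{lemma}
\begin{proof}
Initially $\mu(V(F))=2M$. Assume that the mass bound holds before the current step and all earlier ones. Then $t(v)\le L$ by \eqref{eq:volume}. If all $\Lambda$ tests of a search failed, its last pad would have mass greater than $(1+\eta)^\Lambda\ge2^L\ge4M$. Thus a suitable radius exists.

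Follow one current copy of $v$ through the members that contained it. A copy charged in a light step passes only to the pad, which has at most half as many vertices as $S$. In a heavy step, both searches returned pads with more than $|S|/2$ vertices and radius at most $d/4$. The cores $B_+^\circ$ and $B_-^\circ$ contain these pads. Hence each of the three new sets has at most half the size or half the scale of $S$. Size and scale can each be halved at most $L$ times. The history of a copy therefore includes at most $2L$ charges, counting the current step.

Every charge to $v$ belongs to the history of one of its at most $L$ current copies, so $v$ has been charged at most $2L^2$ times. Measure each charge by the mass of the vertex just before that step. Masses never decrease, so
\begin{equation}\label{eq:charged}
 \text{the total charged mass is at most }2L^2\cdot4M=8L^2M.
\end{equation}

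A light step duplicates only its shell and increases the total mass by $\mu(\partial B)\le\eta\mu(B^\circ)$. In a heavy step, the $\Lambda$ candidate shells in one direction are disjoint, so each chosen shell has mass at most $\mu(S)/\Lambda\le\eta\mu(S)$. A vertex gains at most one copy for each of the two shells that contains it. The total mass thus increases by at most $\mu(\partial B_+)+2\mu(\partial B_-)\le3\eta\mu(S)$. In both cases, the increase is at most $3\eta$ times the mass charged. After the current step, the total mass is at most $2M+3\eta\cdot8L^2M=4M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Every step charges a vertex, so Lemma~\ref{lem:overlap} shows that the algorithm terminates and proves (i). Recording a region charges all of its more than $Z$ vertices, which gives (ii).

For (iii), let $P$ have no $\rho$-anchored vertex. By \eqref{eq:anchor}, every member that meets $P$ at any time has scale at least $\rho$. All splits of such members are $\rho/(4\Lambda)$-padded, and Lemma~\ref{lem:composition} gives at most $4\Lambda w(P)/\rho$ descents.

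A truncated Dijkstra search that returns a pad $B$ takes $\vol(B)L^{\OO(1)}$ time, and $\vol(B)\le\mu(B)\le2\mu(B^\circ)$. In a light step, the other search runs no longer than the successful one. A heavy step takes $\vol(S)L^{\OO(1)}$ time. We keep membership flags for the member being processed, and after a light step we continue with $S\setminus B^\circ$ by clearing the flags of the core. Every other new member has volume at most twice the mass charged by the step that created it. Each step therefore costs $L^{\OO(1)}$ times its charged mass, and \eqref{eq:charged} gives the time bound.
\end{proof}

\section{DAG projections}\label{sec:upper}

\subsection{Algorithm}

Set
\[
 \sigma_0=n^{1/\log\log n},\qquad J=\lceil11\log\log n\rceil,\qquad
 \eps_0=\frac{\eps}{8J},\qquad q=1+\lfloor48L^3/\eps_0\rfloor.
\]
The parameter $\sigma_0$ caps the size reduction in order to keep the running time almost linear. The algorithm calls $\Word(G)$ and applies Lemma~\ref{lem:words}.

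\begin{quote}\small
\textbf{Algorithm 2.} $\Word(F)$.
\begin{enumerate}[label=\arabic*.]
\item If $N\le(2L)^{24}$, return $N$ repetitions of a list of $V(F)$.
\item Put $\sigma=\min\{N^{1/14},\sigma_0\}$ and $Z=N/\sigma$. Apply Theorem~\ref{thm:decomp}. Let $\Scov$ be the concatenation of the words $\Word(F[Y_i])$ in the order of the cover.
\item For each region $(x,S)$, list the vertices that reach $x$ in $F[S]$ by decreasing distance to $x$. Let $\Sin$ be the concatenation of these lists. Define $\Sout$ in the same way, using the vertices reachable from $x$ and increasing distance from $x$.
\item Apply Theorem~\ref{thm:center} to the set of centers. Let $\Sctr$ be the expansion of $\Word(H)$. If there are no centers, let $\Sctr$ be empty.
\item Return $\Scov^q\,\Sin\,\Sctr\,\Sout\,\Scov^q$.
\end{enumerate}
\end{quote}

\begin{lemma}[Depth]\label{lem:depth}
The recursion has depth at most $J$, and every instance is admissible.
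\end{lemma}
\begin{proof}
Each piece has at most $Z$ vertices. There are at most $2L^2\sigma$ centers, so
\[
 |V(H)|\le128L^{12}\sigma^6\le\frac{128L^{12}\sqrt N}{\sigma}\le Z,
\]
where we use $\sigma^7\le\sqrt N$ and $\sqrt N>(2L)^{12}$. Along a chain of calls, at most $\log\log n$ calls have $\sigma=\sigma_0$. Every other call that recurses multiplies $\log N$ by at most $13/14$, so there are at most $10\log\log n$ of them. The total weight at most doubles at each level. It is thus at most $2^Jn^2W$, which is at most $d_0$ by the choice of $L$.
\end{proof}

\subsection{Correctness}

\begin{lemma}[Stretch]\label{lem:stretch}
If all recursive calls of $\Word(F)$ return words of stretch $\alpha\ge1$, then $\Word(F)$ has stretch $\alpha(1+4\eps_0)$.
\end{lemma}
\begin{proof}
Consider first a monotone walk. Replace each of its subwalks in a member $Y_i$ by a walk with the same ends and at most $\alpha$ times the weight that is contained in $\Word(F[Y_i])$. Keep the edges between the subwalks. The result is contained in $\Scov$. It follows that every walk with at most $q-1$ descents has a replacement in $\Scov^q$ with the same ends and at most $\alpha$ times the weight.

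Every vertex occurs in $\Scov$, so it remains to treat a shortest path $P$ of weight $\ell>0$. Put $\rho=\eps_0\ell\le d_0$. By Theorem~\ref{thm:decomp}(iii), any subpath of $P$ without $\rho$-anchored vertices has at most $\lfloor48L^3/\eps_0\rfloor=q-1$ descents. If $P$ itself has no such vertex, we are done.

Otherwise, let $u$ and $v$ be the first and last $\rho$-anchored vertices of $P$, with centers $x$ and $y$. The parts of $P$ strictly before $u$ and strictly after $v$ have replacements in the first and last copy of $\Scov^q$. Since weights are positive, $\Sin$ contains a $u$-to-$x$ path of weight at most $\rho$, and $\Sout$ contains a $y$-to-$v$ path of weight at most $\rho$. Moreover,
\[
 \dist_F(x,y)\le\dist_F(u,v)+2\rho,
\]
and $\Sctr$ contains an $x$-to-$y$ walk of at most $\alpha$ times this weight. Join these five parts, using the edges of $P$ into $u$ and out of $v$ where they exist. The resulting walk is contained in the output and has weight at most
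\[
 \alpha\ell+2\alpha\rho+2\rho\le\alpha(1+4\eps_0)\ell.\qedhere
\]
\end{proof}

\subsection{Width and running time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A base-case word contains every simple path and has stretch one. By Lemmas~\ref{lem:depth} and~\ref{lem:stretch}, the final stretch is at most $(1+4\eps_0)^J\le e^{\eps/2}\le1+\eps$.

Suppose the recursive calls of an instance return words of width at most $\omega'\ge1$. Then $\Scov$ has width at most $L\omega'$, the words $\Sin$ and $\Sout$ each have width at most $2L^2$, and $\Sctr$ has width at most $2\omega'$. The output has width at most $(2qL+4L^2+2)\omega'$. Since $q=\OO(L^4/\eps)$, the final width is at most
\[
 (2L)^{24}(2qL+4L^2+2)^J=(L/\eps)^{\OO(\log\log n)}.
\]

Apart from its recursive calls and writing its output, an instance takes $M(L\sigma_0)^{\OO(1)}$ time. Its output has length at most $N$ times the width bound. The pieces have total volume at most $LM$, and the center graph has volume at most $2M$. All instances together therefore have volume $(m+n)L^{\OO(J)}$. Summing gives time $(m+n)\,\sigma_0^{\OO(1)}(L/\eps)^{\OO(J)}$. Lemma~\ref{lem:words} converts the word into the required projection.
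\end{proof}

\section{Lower bound}\label{sec:lower}

Fix $\xi$ and let $n$ be sufficiently large. This section uses the parameters
\begin{gather*}
 K=3\lceil(\log n)^{1-\xi}\rceil,\qquad
 b=\lfloor(\log n)^{\xi/3}\rfloor,\qquad h=2^{10}b,\qquad
 k=\lfloor(\xi/3)\log_{20}\log n\rfloor,\\
 R=2h4^kK,\qquad D=2^{20}\lceil\log n\rceil.
\end{gather*}
Let $Q$ be a prime with $RD^{2R+2}<Q\le2RD^{2R+2}$.

\begin{theorem}[Long words]\label{thm:long}
There is a graph $G_k$ with at most $\sqrt n$ vertices and integer weights in $[1,(2h)^k]$, together with a list of terminal pairs, each at distance at most $(2h)^k$, that has the following property. Any word that contains a walk of weight at most $K(2h)^k$ for every terminal pair has length at least $b^k|V(G_k)|$.
\end{theorem}

\subsection{Generators}

Let $\mathrm{Aff}$ be the group of matrices $\left(\begin{smallmatrix}a&c\\0&1\end{smallmatrix}\right)$ over $\mathbb F_Q$ with $a\ne0$. For an element $s$ of a finite group $\Gamma$, let $P_s$ be the permutation matrix of $z\mapsto zs$. Let $U$ be the $\Gamma\times\Gamma$ matrix with all entries $1/|\Gamma|$. Matrix norms are spectral norms.

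The expansion below is a directed form of the Alon--Roichman theorem~\cite{AR94}. We use the following case of the matrix Bernstein inequality~\cite[Theorem 1.6]{Tro12}. If $X_1,\ldots,X_D$ are independent $p\times p$ random matrices with mean zero and norm at most one, then
\begin{equation}\label{eq:bernstein}
 \Pr\Bigl[\,\bigl\|\textstyle\sum_jX_j\bigr\|\ge\lambda D\Bigr]\le2p\,e^{-\lambda^2D/3}\qquad(0<\lambda\le1).
\end{equation}

\begin{lemma}[Generators]\label{lem:generators}
Let $\Gamma=\mathrm{Aff}\times A$, where $A$ is a finite abelian group and $|\Gamma|\le n$. There are $s_1,\ldots,s_D\in\Gamma$ such that
\begin{enumerate}[label=(\roman*)]
\item the products $s_{j_1}\cdots s_{j_t}$ with $0\le t\le R$ have distinct $\mathrm{Aff}$-components for distinct index sequences;
\item $\bigl\|\frac1D\sum_jP_{s_j}-U\bigr\|\le2^{-9}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the $s_j$ independently and uniformly. Let $a_j,c_j$ be the entries of the $\mathrm{Aff}$-component of $s_j$. The upper right entry of a product is
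\[
 \sum_{u=1}^ta_{j_1}\cdots a_{j_{u-1}}c_{j_u}.
\]
As a polynomial, this has one monomial of each degree $1,\ldots,t$, and the monomial of degree $u$ identifies $j_u$. Distinct sequences thus give distinct polynomials of degree at most $R$. By the Schwartz--Zippel lemma~\cite{Sch80}, two of them take the same value with probability at most $R/(Q-1)$. There are at most $D^{2R+2}/2$ pairs of sequences, so (i) fails with probability at most $1/2$.

The matrices $P_{s_j}-U$ have mean zero and norm at most one. By \eqref{eq:bernstein}, (ii) fails with probability at most $2n\cdot n^{-4/3}<1/2$.
\end{proof}

\subsection{Construction}

We define graphs $G_0,\ldots,G_k$. The graph $G_i$ has a list of $f_i$ \emph{routes}. Each route has a start and an end at distance at most $(2h)^i$, and different routes may share terminals. We allow parallel edges during the construction. The graph $G_0$ has one vertex and one route, from this vertex to itself.

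Given $G_{i-1}$, put $f=f_{i-1}$ and denote the start and end of route $r\in\{0,\ldots,f-1\}$ by $u_r$ and $v_r$. Set
\[
 A=\mathbb Z_{hf^2}\times\mathbb Z_{hf^2},\qquad
 \Gamma=\Gamma_i=\mathrm{Aff}\times A,\qquad g_r=(r,r^2)\in A.
\]
We regard $g_r$ as a central element of $\Gamma$. Take $s_1,\ldots,s_D$ from Lemma~\ref{lem:generators}; its size hypothesis is checked below.

The graph $G_i$ has a copy of $G_{i-1}$ for every $z\in\Gamma$, whose vertices we write as $(z,v)$. For all $z$, $j$, and $r$, add a \emph{level-$i$ edge}
\[
 (z,v_r)\longrightarrow(zs_jg_r,\,u_r)
\]
with label $(j,r)$ and weight $(2h)^{i-1}$. A route of $G_i$ is a tuple $(z_1,r,j_1,\ldots,j_{h-1})$. It determines the copies
\begin{equation}\label{eq:route}
 z_{t+1}=z_ts_{j_t}g_r\qquad(1\le t<h),
\end{equation}
starts at $(z_1,u_r)$, and ends at $(z_h,v_r)$. Following route $r$ inside each of these $h$ copies gives a walk of weight at most $(2h-1)(2h)^{i-1}\le(2h)^i$.

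For the size, put $X=Q^2h^2D^h$. Then
\[
 f_i=|\Gamma_i|f_{i-1}D^{h-1}\le Xf_{i-1}^5,\qquad\log X=\OO(R\log D).
\]
Since $f_0=1$ and $20^k\le(\log n)^{\xi/3}$, every $i\le k$ satisfies
\[
 \log f_i\le5^k\log X=\OO(20^kKh\log\log n)
 =\OO\bigl((\log n)^{1-\xi/3}\log\log n\bigr).
\]
Thus $f_i\le\sqrt n$ for large $n$. Both $|\Gamma_i|$ and $|V(G_i)|=|\Gamma_1|\cdots|\Gamma_i|$ are at most $f_i$, as required.

\begin{lemma}[Rigidity]\label{lem:rigid}
Consider a walk in $G_i$ from the start to the end of the route $(z_1,r,j_1,\ldots,j_{h-1})$ that uses at most $R$ level-$i$ edges. Deleting these edges leaves $h$ inner walks, and the $t$-th runs from $u_r$ to $v_r$ inside copy $z_t$.
\end{lemma}
\begin{proof}
Let $(j'_1,r_1),(j'_2,r_2),\ldots$ be the labels of its level-$i$ edges. Then
\[
 \prod_ts_{j'_t}g_{r_t}=z_1^{-1}z_h=\prod_{t=1}^{h-1}s_{j_t}g_r.
\]
By Lemma~\ref{lem:generators}(i), there are exactly $h-1$ labels and $j'_t=j_t$ for all $t$. Cancelling the generators gives $\sum_tg_{r_t}=(h-1)g_r$ in $A$. All coordinate sums are smaller than $hf^2$, so
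\[
 \sum_tr_t=(h-1)r,\qquad\sum_tr_t^2=(h-1)r^2
\]
hold over the integers. Therefore $\sum_t(r_t-r)^2=0$. Every label is $(j_t,r)$, which determines the copies and the terminals used in them.
\end{proof}

\subsection{Subsequences of a random route}

The next lemma shows that a short word over $\Gamma$ cannot follow even half of a typical route. It uses the standard hitting estimate for expander walks~\cite{AKS87}.

\begin{lemma}[Random routes]\label{lem:random}
Let $\Theta$ be a word over $\Gamma=\Gamma_i$ of length at most $b|\Gamma|$, and choose a route of $G_i$ uniformly. With probability at least $1-2^{-h}$, there is no set $I\subseteq\{1,\ldots,h\}$ with $|I|\ge h/2$ such that $(z_t)_{t\in I}$ is a subsequence of $\Theta$.
\end{lemma}
\begin{proof}
Condition on $r$. By \eqref{eq:route}, the copies form a Markov chain with uniform initial state and transition matrix $T=\frac1D\sum_jP_{s_j}P_{g_r}$. This matrix is doubly stochastic and satisfies $\|T-U\|\le2^{-9}$. Hence $T^p-U=(T-U)^p$ has norm at most $2^{-9}$ for every $p\ge1$.

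Call a subset of $\Gamma$ \emph{small} if it has at most $2^{-9}|\Gamma|$ elements. If $\Pi,\Pi'$ are the coordinate projections onto two small sets, then
\[
 \|\Pi T^p\Pi'\|\le\|\Pi U\Pi'\|+2^{-9}\le2^{-8}.
\]
Fix positions $t_1<\cdots<t_a$ and small sets $S_1,\ldots,S_a$, with projections $\Pi_1,\ldots,\Pi_a$. Then
\begin{equation}\label{eq:hitting}
 \Pr[z_{t_1}\in S_1,\ldots,z_{t_a}\in S_a]
 =\frac1{|\Gamma|}\mathbf 1^{\top}\Pi_1T^{t_2-t_1}\Pi_2\cdots T^{t_a-t_{a-1}}\Pi_a\mathbf 1
 \le2^{-8a}.
\end{equation}

Divide $\Theta$ into $h$ intervals of length at most $\lceil|\Gamma|/2^{10}\rceil$. Since $|\Gamma|\ge2^{10}$, the letters of each interval form a small set. An occurrence of $(z_t)_{t\in I}$ in $\Theta$ gives a nondecreasing map from $I$ to the intervals. There are at most $2^h\binom{2h}{h}\le2^{3h}$ choices of $I$ and this map. By \eqref{eq:hitting}, each choice with $|I|\ge h/2$ is realized with probability at most $2^{-4h}$. A union bound completes the proof.
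\end{proof}

\subsection{Multiplying the levels}

Put $K_i=4^{k-i}K$ and $\beta_i=b^i|V(G_i)|$. A word over $V(G_i)$ \emph{serves} a route if it contains a walk of weight at most $K_i(2h)^i$ from the start of the route to its end. Let $p_i$ be the largest fraction of the routes of $G_i$ served by a word of length less than $\beta_i$. Since $\beta_0=1$, we have $p_0=0$.

\begin{lemma}[One level]\label{lem:level}
For $1\le i\le k$, we have $p_i\le h^2p_{i-1}+2^{-h}$.
\end{lemma}
\begin{proof}
Let $\Sigma$ have length less than $\beta_i=b|\Gamma|\beta_{i-1}$. For $z\in\Gamma$, let $\Sigma_z$ be the subword formed by the letters in copy $z$. Declare every $\beta_{i-1}$-th letter of $\Sigma_z$ a \emph{checkpoint} of $z$. Reading all checkpoints in the order of $\Sigma$, and recording only their copies, gives a word $\Theta$ over $\Gamma$ of length less than $b|\Gamma|$.

Removing the checkpoints divides each $\Sigma_z$ into \emph{blocks} of length less than $\beta_{i-1}$. There are at most $(b+1)|\Gamma|\le h|\Gamma|$ blocks in total. Call a pair $(z,r)$ \emph{easy} if some block of $\Sigma_z$, viewed as a word over $V(G_{i-1})$, serves route $r$. Each block serves at most $p_{i-1}f_{i-1}$ routes, so at most an $hp_{i-1}$ fraction of all pairs are easy. For a uniform route of $G_i$, each pair $(z_t,r)$ is uniform. The probability that any of its $h$ pairs is easy is therefore at most $h^2p_{i-1}$.

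Now suppose that $\Sigma$ serves a route with no easy pair, and fix an occurrence of the serving walk. This walk has at most $2hK_i\le R$ level-$i$ edges, so Lemma~\ref{lem:rigid} applies. Its $h$ inner walks have total weight at most $2hK_i(2h)^{i-1}$. At least half of them have weight at most $4K_i(2h)^{i-1}=K_{i-1}(2h)^{i-1}$; let $I$ be the set of their indices.

For $t\in I$, the $t$-th inner walk cannot lie in one block, because $(z_t,r)$ is not easy. Hence the interval of $\Sigma$ from its first letter to its last contains a checkpoint of $z_t$. These intervals are disjoint and appear in order, so $(z_t)_{t\in I}$ is a subsequence of $\Theta$. By Lemma~\ref{lem:random}, this happens for at most a $2^{-h}$ fraction of the routes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Lemma~\ref{lem:level} gives $p_k\le h^{2k}2^{-h}$. This is less than one for large $n$, because $k\log h=\OO((\log\log n)^2)=o(h)$. A word that serves every route of $G_k$ thus has length at least $\beta_k$. Deleting loops and all but the lightest of any parallel edges preserves distances and creates no new walks.
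\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\nu=|V(G_k)|\le\sqrt n$ and $\tau=\lfloor n/\nu\rfloor\ge2$. Replace each vertex of $G_k$ by a directed path of $\tau$ vertices with unit weights. An edge $(u,v)$ now runs from the last vertex of the path of $u$ to the first vertex of the path of $v$, and its weight is multiplied by $\tau$. Add isolated vertices to reach $n$ vertices. The resulting graph $G$ has at most $n+\nu^2\le2n$ edges, and its weights are at most $\tau(2h)^k\le n^2$.

For a terminal pair $(u,v)$ of $G_k$, consider the first vertex of the path of $u$ and the last vertex of the path of $v$. A shortest $u$-to-$v$ path in $G_k$ has at most $(2h)^k+1$ vertices, so these two vertices are at distance at most $3\tau(2h)^k$ in $G$. A projection with stretch at most $K/3$ therefore has a path whose image joins them with weight at most $K\tau(2h)^k$. This image traverses in full every replacement path that it visits. It corresponds to a $u$-to-$v$ walk in $G_k$ of weight at most $K(2h)^k$.

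List the nonisolated vertices of the projection in topological order. For each $1\le t\le\tau$, keep only the copies of the $t$-th vertices of the replacement paths. By Lemma~\ref{lem:words}, this gives a word over $V(G_k)$ that satisfies the hypothesis of Theorem~\ref{thm:long}. The $\tau$ words use disjoint sets of copies, so the projection has at least $\tau b^k\nu\ge b^kn/2$ nonisolated vertices, and hence at least $b^kn/4$ edges. Finally, $K/3\ge(\log n)^{1-\xi}$ and $b^k=(\log n)^{\Omega(\xi^2\log\log n)}$.
\end{proof}

\begin{thebibliography}{BNWN25}\small

\bibitem[ABP18]{ABP18} A.~Abboud, G.~Bodwin, and S.~Pettie. A hierarchy of lower bounds for sublinear additive spanners. \emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem[AHW25]{AHW25} S.~Assadi, G.~Hoppenworth, and N.~Wein. Covering approximate shortest paths with DAGs. In \emph{STOC}, 2025.

\bibitem[AKS87]{AKS87} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Deterministic simulation in LOGSPACE. In \emph{STOC}, 1987.

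\bibitem[AP90]{AP90} B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem[AR94]{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms}, 5(2), 1994.

\bibitem[BDH+26]{BDH+26} B.~Bals, D.~Dadush, G.~Hoppenworth, Y.~Nazari, and R.~Rao K.N. Faster directed hopsets, distance preservers, and deterministic shortcut sets. arXiv:2610.12057, 2026.

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32(12), 1946.

\bibitem[BNWN25]{BNWN25} A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{Commun. ACM}, 68(2), 2025.

\bibitem[Bod21]{Bod21} G.~Bodwin. New results on linear size distance preservers. \emph{SIAM J. Comput.}, 50(2), 2021.

\bibitem[CE06]{CE06} D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.}, 20(2), 2006.

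\bibitem[CLRS20]{CLRS20} S.~Chechik, Y.~P. Liu, O.~Rotem, and A.~Sidford. Constant girth approximation for directed graphs in subquadratic time. In \emph{STOC}, 2020.

\bibitem[Duo26]{Duo26} K.~Duong. Size-sensitive padded decompositions for faster deterministic negative-weight shortest paths. arXiv:2609.05590, 2026.

\bibitem[EP04]{EP04} M.~Elkin and D.~Peleg. $(1+\epsilon,\beta)$-spanner constructions for general graphs. \emph{SIAM J. Comput.}, 33(3), 2004.

\bibitem[Fil26]{Fil26} A.~Filtser. Stochastic embedding of digraphs into DAGs. In \emph{SODA}, 2026.

\bibitem[Hes03]{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.

\bibitem[HJS26a]{HJS26a} B.~Haeupler, Y.~Jiang, and T.~Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551.

\bibitem[HJS26b]{HJS26b} B.~Haeupler, Y.~Jiang, and T.~Saranurak. DAG projections: Reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.

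\bibitem[HM94]{HM94} D.~Hartvigsen and R.~Mardon. The all-pairs min cut problem and the minimum cycle basis problem on planar graphs. \emph{SIAM J. Discrete Math.}, 7(3), 1994.

\bibitem[Li26]{Li26} J.~Li. Deterministic padded decompositions and negative-weight shortest paths. 2026.

\bibitem[LMR26]{LMR26} J.~Li, C.~Mowry, and S.~Rao. Faster negative-weight shortest paths and directed low-diameter decompositions. In \emph{SODA}, 2026.

\bibitem[Sch80]{Sch80} J.~T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM}, 27(4), 1980.

\bibitem[Sey95]{Sey95} P.~D. Seymour. Packing directed circuits fractionally. \emph{Combinatorica}, 15(2), 1995.

\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12(4), 2012.

\bibitem[TZ06]{TZ06} M.~Thorup and U.~Zwick. Spanners and emulators with sublinear distance errors. In \emph{SODA}, 2006.

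\end{thebibliography}

\end{document}
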